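# The critical locus and the top two Betti numbers of the Milnor fibre, with a proof of Bobadilla's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tibăr's exact sequence presents the top two homology groups of the Milnor fibre of a non-isolated singularity as the kernel and cokernel of one map. For functions on a smooth space we prove new, sharp bounds for both groups in terms of the local ring of a distinguished part of the critical locus. In particular, if the critical locus is an irreducible curve and the top Betti number vanishes, then the curve is smooth. This proves Fernández de Bobadilla's conjecture in a stronger form.

## 1. Results

Let $f:(\mathbb C^{n+1},0)\to(\mathbb C,0)$, $n\ge1$, be a non-constant holomorphic germ. Assume that its reduced critical locus $\Sigma$ has dimension $s\ge1$. Let $F$ be the Milnor fibre and put $b_k=\dim\tilde H^k(F;\mathbb Q)$.

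We work on a small ball $X$, which we shrink freely. Let $i:\{0\}\to X$ and $j:X\setminus0\to X$ be the inclusions. Let $P$ be the perverse sheaf of vanishing cycles, so that $H^ki^*P=\tilde H^{n+k}(F;\mathbb Q)$. Put
$$\kappa=\dim H^{-1}(i^*Rj_*j^*P).$$

If $s=1$, each branch $C$ of $\Sigma$ has a transversal Milnor number $\mu_C$ and a vertical monodromy $\nu_C$. In that case $\kappa=\sum_C\dim\ker(\nu_C-1)$.

### What was known

Tibăr's main theorem [Ti, Theorem 2.2] gives an exact sequence
$$0\to H_n(F)\to\mathbb Z^{\lambda^0}\xrightarrow{\ \partial\ }H_n(F'_D,F')\to\tilde H_{n-1}(F)\to0 .$$
Here $\lambda^0$ is a Lê number, and $(F'_D,F')$ is the slice of the Milnor tube and fibre by a nearby hyperplane. For $s=1$ the third group has rank $\lambda^1=\sum_C\mu_C\operatorname{mult}C$. The best general bounds I know are the following.

* One has $b_{n-1}\le\kappa$. For $s=1$ this is due to Siersma [Si2]; see also [Ti, Corollary 3.2]. For all $s$ see Dimca–Saito [DS] and Maxim–Păunescu–Tibăr [MPT].
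* For $s=1$, one has $b_{n-1}<\lambda^1$ unless $f$ is a $\mu$-constant family (Tibăr [Ti, Corollary 4.2], Lê–Massey [LM]). This gains at most one over $\kappa$.
* Massey [M2] bounds $b_n$ from below using $\lambda^0$ and the monodromy of the slice. For $s=1$ his bound reads $b_n\ge\kappa-b_{n-1}$.

More is known under extra hypotheses. If $\Sigma$ is a complete intersection curve with transversal type $A_1$, then $b_{n-1}\le1$ (Siersma [Si1]). Other refinements use an auxiliary deformation [ST] or treat special cases [M4].

*Bobadilla's conjecture* [M1, Conjecture 1.3] says that if $\Sigma$ is an irreducible curve and the cohomology of the Milnor fibre is constant along $\Sigma$, then $\Sigma$ is smooth. Massey recast it as a statement about the vanishing of
$$\beta_f=b_n-b_{n-1}+\sum_C\mu_C .$$
Special cases, including $n=1$, are proved in [HM] and [Si3]. The conjecture is listed as open in [M3].

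### What is new

Let $\tilde\alpha_x(f)$ be the minimal exponent of $f$ at $x$, that is, minus the largest root of the reduced Bernstein–Sato polynomial. Define
$$\alpha=\min_{x\in\Sigma\setminus0}\tilde\alpha_x(f),\qquad W=\overline{\{x\in\Sigma\setminus0:\tilde\alpha_x(f)=\alpha\}} .$$
Give $W$ its reduced structure and let $(R,\mathfrak m)$ be its local ring at $0$.

If $s=1$, then $W$ is the union of those branches whose transversal singularity has the lowest first spectral number. So **$W=\Sigma$ if the curve $\Sigma$ is irreducible, or if all its branches have the same transversal type.** For a curve $W$ with normalisation $\tilde R$, put
$$\ell(W)=\dim R/(R:\tilde R),\qquad \operatorname{type}(W)=\dim (R:\mathfrak m)/R .$$
These are the colength of the conductor and the Cohen–Macaulay type. The number $\ell(W)$ vanishes exactly when $W$ is smooth.

**Theorem A.** *Let $s=1$. Let $r$ be the number of branches of $W$ with unipotent vertical monodromy. Put $\varepsilon=1$ if $2\alpha\in\mathbb Z$, and $\varepsilon=2$ otherwise. Then*
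$$b_{n-1}\le\kappa-\varepsilon\,\bigl(r-\operatorname{type}(W)\bigr),\tag{1}$$
$$b_n\ge\ell(W),\tag{2}$$
$$b_n+(\kappa-b_{n-1})\ge2\,\ell(W).\tag{3}$$
*For every $n\ge2$ there is an $f$ with singular $W$ for which all three are equalities.*

In terms of Tibăr's sequence, the range $\lambda^1-\kappa\le\operatorname{rk}\partial\le\lambda^0$ shrinks at both ends:
$$\lambda^1-\kappa+\varepsilon\max\{0,\,r-\operatorname{type}(W)\}\ \le\ \operatorname{rk}\partial\ \le\ \lambda^0-\ell(W).$$

The invariant $\ell$ extends to all dimensions. Call $\pi:Y\to X$ *admissible* if $Y$ is smooth, $\pi$ is projective and an isomorphism over $X\setminus0$, and $E=\pi^{-1}(0)$ is a divisor. Let $W'$ be the strict transform of $W$. Let $\mathfrak t_\pi\subset R$ be the ideal of those $g$ for which multiplication by $g$ factors, near $0$, as
$$\mathcal O_W\to \mathbf R\pi_*\mathcal O_{W'}\to\mathcal O_W,$$
where the first arrow is the natural one. Put
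$$\ell(W)=\sup_\pi\dim R/\mathfrak t_\pi .$$
For a curve, $\mathfrak t_\pi$ is the conductor of $\pi_*\mathcal O_{W'}$, so the two definitions agree.

**Theorem B.** *Inequalities (2) and (3) hold for every $s\ge1$.*

**Corollary C.** *If $\Sigma$ is an irreducible curve and $b_n=0$, then $\Sigma$ is smooth. In particular Bobadilla's conjecture holds. For any $f$ with $s=1$,*
$$\beta_f\ge2\,\ell(W)+\sum_C\operatorname{rk}(\nu_C-1),$$
*and $\beta_f=0$ implies that $\Sigma$ is smooth (Massey's beta conjecture).*

**Corollary D.** *Let $\Sigma$ be Cohen–Macaulay of dimension $s$; this is automatic for $s=1$. If the generic transversal type is $A_1$ on every component, then $b_{n-s}\le\operatorname{type}(\Sigma)$. If it is $A_2$ on every component, then $b_{n-s}\le2\operatorname{type}(\Sigma)$.*

Thus Siersma's bound $b_{n-1}\le1$ holds for all Gorenstein curves. As I recall, the case $A_1$, $s=1$ was raised as a question by van Straten [vS]. For cones over nodal hypersurfaces and cuspidal curves, the link between $b_{n-1}$ and the ideal of $\Sigma$ is known from defect formulas [Di, Kl].

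**Corollary E.** *Suppose $W\setminus0$ is smooth. If $b_n=0$, then $W$ is normal with at most a rational singularity. If $W$ is Gorenstein of dimension at least $2$, then $b_n\ge p_g(W)$.*

Tibăr also allows singular ambient spaces. We do not, and Corollary C fails for them (§6).

The starting point of the proof is that the lowest Hodge piece of the vanishing cycles is a cyclic module. Schnell and Yang [SY] used this to prove that the "centre of minimal exponent" is normal, extending Kawamata's theorem on minimal log canonical centres [Ka]. When $W$ is a singular curve, that centre is just the origin. We instead compare the lowest Hodge pieces of three extensions of $j^*P$ across the origin.

## 2. Input from Hodge modules

Put $N=n+1$.

### The microlocal filtration

Let $B=\bigoplus_{k\ge0}\mathcal O_X\partial_t^k\delta_f$ be the direct image of $\mathcal O_X$ under the graph of $f$. Let $F_pB$ be the part of order at most $p$ in $\partial_t$. We have
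$$\partial_{x_l}(g\,\partial_t^k\delta_f)=(\partial_lg)\,\partial_t^k\delta_f-(\partial_lf)\,g\,\partial_t^{k+1}\delta_f.\tag{4}$$
Let $V^\bullet B$ be the Kashiwara–Malgrange filtration, indexed so that $\partial_tt-a$ is nilpotent on $\operatorname{Gr}_V^aB$. Recall that $\delta_f\in V^{>0}B$.

Write $\gamma\in\mathbb Q_{\ge0}$ as $\gamma=p+a$ with $p\in\mathbb Z$ and $0\le a<1$. Let $I^\gamma$ be the ideal of coefficients of $\partial_t^p\delta_f$ in elements of $F_pB\cap V^aB$. Define $I^{>\gamma}$ in the same way from $V^{>a}B$. For $\gamma\le0$ both ideals are $\mathcal O_X$.

These coherent ideals form Saito's microlocal $V$-filtration. It is decreasing, discrete and left continuous, and $I^{>\gamma}=I^{\gamma+\eta}$ for small $\eta>0$. Moreover, $I^\gamma_x=\mathcal O_{X,x}$ if and only if $\gamma\le\tilde\alpha_x(f)$. See [Sa3, §1] and [SY].

At a general point of an $s$-dimensional component of $\Sigma$, the number $\tilde\alpha_x(f)$ is the first spectral number of the transversal singularity, by restriction to general slices [SY]. By the symmetry of the spectrum it is at most $(N-s)/2$. Hence $\alpha$ is well defined, and
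$$\alpha<N/2,\qquad I^\alpha=\mathcal O_X\ \text{ on }X\setminus0,\qquad W=V(I^{>\alpha})_{\rm red}.\tag{5}$$

### Notation

An *object* is a graded-polarisable mixed Hodge module $K$ with an automorphism $T$ of finite order. Morphisms commute with $T$. Let $(\mathcal K,F_\bullet)$ be the underlying filtered right $\mathcal D$-module. On $X$ we identify left and right modules using $dx_0\wedge\dots\wedge dx_n$. For $\gamma\in\mathbb Q$ put
$$G^\gamma K=\operatorname{Gr}^F_{\lceil\gamma\rceil-N}\ker\bigl(T-e^{-2\pi\sqrt{-1}\gamma}\mid\mathcal K\bigr).$$

Say that $K$ has *level $\ge\alpha$* if $G^\gamma K=0$ for all $\gamma<\alpha$. In that case $G^\alpha K$ is a step of the Hodge filtration of an eigenspace, so it is a coherent $\mathcal O$-submodule of $\mathcal K$.

On $X$ we also put
$$\bar G^\gamma K=G^\gamma K\Big/\sum_l (G^{\gamma-1}K)\,\partial_{x_l}.$$
For a mixed Hodge structure $H$ with such an automorphism, write $H^\gamma=G^\gamma H$. The $\mathcal D$-module of $i_*H$ is $H\otimes\mathbb C[\partial_{x_0},\dots,\partial_{x_n}]$. Therefore $\bar G^\gamma(i_*H)=H^\gamma$. If $i_*H$ has level $\ge\alpha$, then also $G^\alpha(i_*H)=H^\alpha$.

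### Saito's theorems

We use the following results, all valid on complex manifolds.

**(H1) Strictness** [Sa1, 5.1.14]. Mixed Hodge modules form an abelian category with an exact faithful functor to perverse sheaves. Morphisms are strict for $F_\bullet$. Hence $G^\gamma$ is exact and $\bar G^\gamma$ is right exact.

**(H2) Vanishing cycles** [Sa1, §5; Sa2, §2]. The sheaf $P$ underlies an object $M=\varphi_f\mathbb Q_X^H[N]$, with $T$ given by the semisimple part of the monodromy. Its $\mathcal D$-module is $\mathcal M=\bigoplus_{0\le a<1}\operatorname{Gr}_V^aB$, and $T$ acts on $\operatorname{Gr}_V^aB$ by $e^{-2\pi\sqrt{-1}a}$. The step $F_pB$ induces $F_{p+1-N}$ for $a\neq0$, and $F_{p-N}$ for $a=0$. Thus
$$G^\gamma M=I^\gamma/I^{>\gamma}.$$

**(H3) Duality** [Sa2, 2.6]. Split $M=M_1\oplus M_{\ne1}$ according to the eigenvalues of $T$. There are self-dualities $\mathbb DM_1\cong M_1(N)$ and $\mathbb DM_{\ne1}\cong M_{\ne1}(N-1)$, whose pairings are $T$-invariant.

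**(H4) Support** [Sa1, 3.2.6]. If $K$ is supported in $\{g=0\}$, then $gF_p\mathcal K\subset F_{p-1}\mathcal K$. So $g$ kills every $G^\gamma K$.

**(H5) Localisation** [Sa2, 2.8, 2.11; Sa1, 3.2.2, 3.2.3]. Let $E$ be a divisor and $\iota$ the inclusion of its complement. There are functorial morphisms $K(!E)\to K\to K(*E)$ lifting $\iota_!\iota^*\to\mathrm{id}\to R\iota_*\iota^*$.

Suppose $E=\{z=0\}$ for a coordinate $z$. The general case reduces locally to this one by a graph embedding. Let $U_\bullet$ be the increasing Kashiwara–Malgrange filtration along $E$, indexed so that the $\operatorname{Gr}^U_b$ with $-1\le b<0$ give the nearby cycles. The map $\mathcal K(!E)\to\mathcal K(*E)$ is bijective on $U_{<0}$. On $\mathcal K(*E)$ the function $z$ acts bijectively, and $zU_0=U_{-1}$. Finally,
$$F_p\mathcal K(!E)=\sum_{k\ge0}(U_{<0}\cap\iota_*\iota^*F_{p-k})\partial_z^k,\qquad F_p\mathcal K(*E)=\sum_{k\ge0}(U_{0}\cap\iota_*\iota^*F_{p-k})\partial_z^k .$$

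Consequently, if $K$ has level $\ge\alpha$ off $E$, then $K(!E)$ and $K(*E)$ have level $\ge\alpha$, and
$$G^\alpha K(!E)=U_{<0}\cap\iota_*\iota^*G^\alpha K,\qquad G^\alpha K(*E)=U_0\cap\iota_*\iota^*G^\alpha K.\tag{6}$$
Neither of these two sheaves has a nonzero section supported on $E$.

**(H6) Projective direct images** [Sa1, 5.3.1; Sa2, 2.14]. For projective $\pi$, the functors $\mathcal H^k\pi_*$ commute with vanishing cycles and preserve purity. Pure modules decompose by strict support. The filtered direct image is strict. Hence, if $K$ has level $\ge\alpha$, so does $\mathcal H^k\pi_*K$, and
$$G^\alpha\mathcal H^k\pi_*K=R^k\pi_*G^\alpha K .$$

## 3. Three modules on $W$

**Lemma 1.** *On $X\setminus0$, the object $M$ has level $\ge\alpha$ and $G^\alpha M=\mathcal O_W$.*

*Proof.* By (5) and (H2), on $X\setminus0$ the level is $\ge\alpha$ and $G^\alpha M=\mathcal O_X/I^{>\alpha}$. It remains to show that $I^{>\alpha}$ is radical there.

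Let $g\ne0$ be a local function vanishing on $W$. Let $K$ be the kernel of $M\to M(*\{g=0\})$. A power of $g$ kills $G^\alpha M$, so $G^\alpha M$ maps to zero in the localisation. By (H1), $G^\alpha M=G^\alpha K$. By (H4), $g$ kills this sheaf. Hence $g\in I^{>\alpha}$. ∎

Fix an admissible $\pi:Y\to X$ and put
$$M_Y=\varphi_{f\circ\pi}\mathbb Q^H_Y[N],\qquad M_!=\mathcal H^0\pi_*\bigl(M_Y(!E)\bigr),\qquad M_*=\mathcal H^0\pi_*\bigl(M_Y(*E)\bigr).$$

The module $\mathcal H^0\pi_*\mathbb Q_Y^H[N]$ is the direct sum of $\mathbb Q_X^H[N]$ and a module supported at $0$. By (H6), $M$ is therefore a direct summand of $\mathcal H^0\pi_*M_Y$. We obtain morphisms
$$M_!\xrightarrow{\ u\ }M\xrightarrow{\ v\ }M_*$$
that are the identity on $X\setminus0$.

On perverse sheaves these are the adjunction maps
$${}^pH^0j_!j^*P\to P\to{}^pH^0Rj_*j^*P,$$
since such maps are determined by their restrictions to $X\setminus0$. Hence
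$$\operatorname{coker}u=i_*Q,\qquad \ker v=i_*S,$$
where $Q=H^0i^*P=H^n(F;\mathbb Q)$ and $S=H^0i^!P$. These are the largest quotient and the largest subobject of $M$ supported at $0$.

Let $c:S\to Q$ be the composite through $M$, and put $d=\kappa-b_{n-1}$.

**Lemma 2.** *One has $\dim S^\gamma=\dim Q^{N-\gamma}$ for all $\gamma$, and $\dim\ker c=\dim\operatorname{coker}c=d$.*

*Proof.* Duality exchanges the largest subobject and the largest quotient supported at $0$. So (H3) gives perfect $T$-invariant pairings of mixed Hodge structures
$$S_1\otimes Q_1\to\mathbb Q(-N),\qquad S_{\ne1}\otimes Q_{\ne1}\to\mathbb Q(1-N).$$
The piece $H^\gamma$ has decreasing Hodge index $N-\lceil\gamma\rceil$. The indices for $\gamma$ and $N-\gamma$ add up to $N$ if $\gamma\in\mathbb Z$, and to $N-1$ otherwise. The corresponding eigenvalues of $T$ are inverse to each other. This proves the first claim. In particular $\dim S=\dim Q$.

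Since $H^{-1}i^!P=0$, the triangle $i^!P\to i^*P\to i^*Rj_*j^*P$ gives an exact sequence
$$0\to\tilde H^{n-1}(F;\mathbb Q)\to H^{-1}(i^*Rj_*j^*P)\to S\xrightarrow{c}Q .$$
The second claim follows. ∎

By Lemma 1, (H5) and (H6), both $M_!$ and $M_*$ have level $\ge\alpha$ on all of $X$. Moreover
$$G^\alpha M_!=\pi_*\mathcal F_!,\qquad G^\alpha M_*=\pi_*\mathcal F_*,$$
where $\mathcal F_!=G^\alpha M_Y(!E)$ and $\mathcal F_*=G^\alpha M_Y(*E)$. The sheaves $\mathcal F_!$ and $\mathcal F_*$ equal $\mathcal O_{W'}$ off $E$ and have no sections supported on $E$. They are therefore $\mathcal O_{W'}$-modules.

Restriction to $X\setminus0$ maps the stalks at $0$ of $G^\alpha M_!$, $G^\alpha M$ and $G^\alpha M_*$ to the ring $(j_*j^*\mathcal O_W)_0$, which contains $R$. Call the images
$$A_!\subset A\subset A_* .$$
The first and third of these restriction maps are injective. By (H2), $A=I^\alpha R$, which is an ideal of $R$.

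Put $M'=\operatorname{im}v$ and $M''=\operatorname{im}(vu)$. They are subobjects of $M_*$, so they have level $\ge\alpha$. By (H1),
$$A=(G^\alpha M')_0,\qquad A_!=(G^\alpha M'')_0 .$$
Since $M'/M''=i_*\operatorname{coker}c$, we get
$$A/A_!\cong(\operatorname{coker}c)^\alpha.\tag{7}$$

## 4. Proof of Theorem B

Put $h=\sum_{\gamma\le\alpha}\dim Q^\gamma$. This number does not depend on $\pi$.

**Lemma 3.** $\dim R/A_!\le h$.

*Proof.* Let $J$ be the Jacobian ideal of $f$. By (4) and (H2),
$$\bar G^\gamma M=I^\gamma/(I^{>\gamma}+JI^{\gamma-1}).$$
Since $J$ vanishes on $W$, the stalk $(\bar G^\gamma M)_0$ surjects onto $I^\gamma R/I^{>\gamma}R$. Right exactness of $\bar G^\gamma$ gives an exact sequence
$$(\bar G^\gamma M_!)_0\to(\bar G^\gamma M)_0\to Q^\gamma\to0 .$$

For $\gamma<\alpha$ the first term vanishes, so $\dim I^\gamma R/I^{>\gamma}R\le\dim Q^\gamma$. Summing over $\gamma<\alpha$ gives
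$$\dim R/A\le\sum_{\gamma<\alpha}\dim Q^\gamma .$$

For $\gamma=\alpha$ we have $I^{>\alpha}R=0$. So the middle term surjects onto $A$, and the first term has image $A_!$ in $A$. Hence $\dim A/A_!\le\dim Q^\alpha$. Adding the two estimates proves the lemma. ∎

**Lemma 4.** $A_!\subset\mathfrak t_\pi$.

*Proof.* For $k>0$, the perverse sheaf of $\mathcal H^k\pi_*(M_Y(!E))$ is ${}^pH^kj_!j^*P$. This vanishes because $j_!$ is right $t$-exact. By (H6), $R^k\pi_*\mathcal F_!=0$ for $k>0$.

An element $g\in A_!$ is a section of $\mathcal F_!$ near $E$. It defines a map $\mathcal O_{W'}\to\mathcal F_!$. The composite
$$\mathcal O_W\to \mathbf R\pi_*\mathcal O_{W'}\to \mathbf R\pi_*\mathcal F_!=\pi_*\mathcal F_!\hookrightarrow\mathcal O_W$$
sends $1$ to $g$. ∎

Lemmas 3 and 4 hold for every admissible $\pi$. They give $\ell(W)\le h\le b_n$, which proves (2).

The map $c$ is a morphism of mixed Hodge structures commuting with $T$. By Lemma 2,
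$$\sum_{\gamma\ge N-\alpha}\dim Q^\gamma\ \ge\ \sum_{\gamma\ge N-\alpha}\dim S^\gamma-\dim\ker c\ =\ h-d .$$
Since $\alpha<N/2$, the ranges $\gamma\le\alpha$ and $\gamma\ge N-\alpha$ are disjoint. Therefore
$$b_n\ge h+(h-d)\ge2\,\ell(W)-d,$$
which is (3). ∎

## 5. Proof of Theorem A

Inequalities (2) and (3) are cases of Theorem B, and sharpness is shown in §6. We prove (1).

**Lemma 5.** $A_*\cap R=A$.

*Proof.* Write $\alpha=p+a$ with $p\in\mathbb Z$ and $0\le a<1$. On $X\setminus0$ we have $I^{k+a}=\mathcal O_X$ for $0\le k\le p$. Induction on $k$ gives $F_pB\subset V^aB$ there. So on $X\setminus 0$, the generator $1$ of $G^\alpha M=\mathcal O_W$ is the class of $\partial_t^p\delta_f$ in $\operatorname{Gr}_V^aB$.

We first extend this generator across the origin as a section of $\mathcal M$. Choose $b\le a$ such that $\partial_t^p\delta_f\in V^bB$ near $0$. The operator $\partial_tt$ on $V^bB/V^{>a}B$ is $\mathcal D_X$-linear and is annihilated by a nonzero polynomial. So this module is the direct sum of its generalised eigenspaces. The summand for the eigenvalue $a$ is $\operatorname{Gr}_V^aB\subset\mathcal M$. Let $\theta$ be the component of $\partial_t^p\delta_f$ in that summand. On $X\setminus0$ the other components vanish, so $\theta$ restricts to the generator $1$.

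Now let $g\in\mathcal O_{X,0}$ satisfy $g|_W\in A_*$. Then some $w\in(G^\alpha M_*)_0$ agrees with $v(g\theta)$ off the origin. The perverse sheaf ${}^pH^0Rj_*j^*P$ has no nonzero subobject supported at $0$. So the $\mathcal D$-module of $M_*$ has no nonzero section supported at $0$, and $w=v(g\theta)$.

Thus $w$ lies both in the $\mathcal D$-module of $M'$ and in the Hodge step $G^\alpha M_*$. The inclusion $M'\subset M_*$ is strict, so $w\in(G^\alpha M')_0=A$. This proves $A_*\cap R\subset A$. The reverse inclusion is clear. ∎

Now let $s=1$. Choose $\pi$ to be a composite of point blow-ups such that the strict transform of $\Sigma$ is a disjoint union of smooth discs, each meeting $E$ transversally at a smooth point of $E$.

**Lemma 6.** *One has $\mathfrak mA_*\subset A_!$ and $\dim A_*/A_!\ge r$.*

*Proof.* We have $A_*=\bigoplus_C A_{*,C}$ and $A_!=\bigoplus_C A_{!,C}$, where $C$ runs over the branches of $W$. The summands are the stalks of $\mathcal F_*$ and $\mathcal F_!$ at the point where the disc over $C$ meets $E$.

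Let $z$ be a local equation of $E$ at that point. It is a coordinate on the disc. Both stalks are finitely generated and torsion-free of rank one over $\mathbb C\{z\}$, hence free.

Since $zU_0=U_{-1}\subset U_{<0}$, formula (6) gives $zA_{*,C}\subset A_{!,C}$. The ideal $\mathfrak m$ maps into $z\mathbb C\{z\}$, so the first claim follows.

The monodromy of the nearby cycles along $z$ is $\nu_C$. If it is unipotent, then $\operatorname{Gr}^U_b=0$ for $-1<b<0$, so $U_{<0}=U_{-1}$. Then (6) gives $A_{!,C}=zA_{*,C}$. Each of the $r$ such branches contributes $1$ to $\dim A_*/A_!$. ∎

By Lemma 6, $\mathfrak mA_*\subset R$. So $A_*$ lies in the total ring of fractions of $R$, inside $R:\mathfrak m$. By Lemma 5, $A_*/A$ embeds in $(R:\mathfrak m)/R$. Using (7),
$$\dim(\operatorname{coker}c)^\alpha=\dim A_*/A_!-\dim A_*/A\ \ge\ r-\operatorname{type}(W).$$

So the eigenvalue $e^{-2\pi\sqrt{-1}\alpha}$ of $T$ on $\operatorname{coker}c$ has multiplicity at least $r-\operatorname{type}(W)$. Since $T$ is defined over $\mathbb Q$, the conjugate eigenvalue has the same multiplicity. The two eigenvalues are distinct if $2\alpha\notin\mathbb Z$. By Lemma 2,
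$$\kappa-b_{n-1}=\dim\operatorname{coker}c\ge\varepsilon\,(r-\operatorname{type}(W)).\qquad∎$$

## 6. Corollaries and examples

**Proof of Corollary C.** If $\Sigma$ is an irreducible curve, then $W=\Sigma$. By (2), $b_n=0$ forces the conductor to be $R$, so $\Sigma$ is smooth.

At points of $\Sigma\setminus0$ the reduced cohomology of the Milnor fibre is concentrated in degree $n-1$. So Bobadilla's hypothesis implies $b_n=0$.

For any $f$ with $s=1$ we have
$$\beta_f=b_n+(\kappa-b_{n-1})+\sum_C\operatorname{rk}(\nu_C-1),$$
and (3) gives the stated inequality. If $\beta_f=0$, then $\Sigma$ is irreducible by [M1, Theorem 5.4]. The inequality then gives $\ell(\Sigma)=0$. ∎

For a Gorenstein curve, $\ell$ equals the $\delta$-invariant. So for an irreducible Gorenstein curve $\Sigma$ we get $\beta_f\ge2\delta(\Sigma)=\mu(\Sigma)$. Massey asked for a relation between these two numbers in [M1, §6].

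**Proof of Corollary D.** First let $s=1$, so that $W=\Sigma$. For type $A_1$ we have $\nu_C=\pm1$, so $\kappa=r$. Then (1) gives $b_{n-1}\le\operatorname{type}(\Sigma)$.

For type $A_2$, the Milnor monodromy makes the transversal cohomology a one-dimensional vector space over $\mathbb Q(\sqrt{-3})$. The map $\nu_C$ commutes with that monodromy, so it is a scalar. Hence $\kappa=2r$. Here $\alpha=\frac{n-1}2+\frac13$, so $\varepsilon=2$. Then (1) gives $b_{n-1}\le2\operatorname{type}(\Sigma)$.

For $s>1$, restrict $f$ to a general linear subspace $L$ through $0$ of codimension $s-1$. The scheme $\Sigma\cap L$ is Cohen–Macaulay and generically reduced, hence reduced. It has the same type as $\Sigma$. It is the critical locus of $f|_L$, with the same transversal types.

By Lê's attaching theorem [Lê], $F$ is obtained from the Milnor fibre of a general hyperplane section by attaching $n$-cells. Iterating, $\tilde H^{n-s}(F)$ injects into $\tilde H^{n-s}$ of the Milnor fibre of $f|_L$. Now apply the case $s=1$. ∎

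**Proof of Corollary E.** Choose an admissible $\pi$ with $W'$ smooth. If $b_n=0$, then $\mathfrak t_\pi=R$ by Theorem B. So $\mathcal O_W\to\mathbf R\pi_*\mathcal O_{W'}$ has a left inverse. Thus $R$ is a direct summand of its normalisation. The complement has finite length, so it is zero, and $W$ is normal.

We finish with Kovács's argument [Ko]. By duality, $\mathbf R\pi_*\omega_{W'}[\dim W]\to\omega_W^\bullet$ has a right inverse. By Grauert–Riemenschneider vanishing, $W$ is then Cohen–Macaulay and $\pi_*\omega_{W'}=\omega_W$. So the singularity is rational.

For the second claim, dualise the factorisation defining $\mathfrak t_\pi$. This gives $\mathfrak t_\pi\omega_W\subset\pi_*\omega_{W'}$. If $\omega_W\cong\mathcal O_W$, it follows that
$$b_n\ge\ell(W)\ge\dim\omega_W/\pi_*\omega_{W'}=p_g(W).\qquad∎$$

**Sharpness.** For $f=xyz$ we have $F\simeq S^1\times S^1$, and $W=\Sigma$ is the union of the three axes. Thus
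$$b_1=2,\quad b_2=1,\quad \kappa=r=3,\quad \varepsilon=1,\quad\operatorname{type}(W)=2,\quad\ell(W)=1 .$$
All of (1), (2) and (3) are equalities. Adding squares of new variables gives such an example for every $n\ge2$.

**The gain over $\kappa$ is unbounded.** Let $f=l_1\cdots l_k$ define $k\ge3$ general planes in $\mathbb C^3$. Then $\kappa=r=\binom k2$. The ideal of $\Sigma$ is minimally generated by the $k$ products $f/l_m$, so $\operatorname{type}(\Sigma)=k-1$ by Hilbert–Burch. Inequality (1) gives $b_1\le k-1$. This is the exact value, because $F$ is a finite cover of the projective complement, whose first Betti number is $k-1$.

**$W$ cannot be replaced by $\Sigma$ in (2).** For $f=z(x^2+y^3)$, the Milnor fibre is the complement of the cusp in $\mathbb C^2$, so $b_2=0$. Here $\Sigma$ is the union of a cusp and the $z$-axis, while $W$ is the $z$-axis.

**Corollary C needs a smooth ambient space.** Let $C$ be a plane cusp. On the hypersurface $C\times\mathbb C^n$, take $f=z_1^2+\dots+z_n^2$. The stratified critical locus is the singular irreducible curve $C\times0$, yet $F\simeq S^{n-1}$.
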